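\documentclass[11pt,a4paper,parskip=half]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[itemize]{leftmargin=18pt,topsep=2pt,itemsep=2pt,parsep=0pt}
\setlist[enumerate]{leftmargin=26pt,itemsep=1pt,parsep=1pt,label=\textup{(\alph*)}}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ol}{\overline}
\newcommand{\alg}[1]{\textit{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\gnu}{gnu}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{The construction of finite groups \\ with polynomial delay}
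\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic algorithm which lists all groups of order $n$,
solvable or not, up to isomorphism with delay polynomial in $n$. Its running
time thus exceeds the number of groups by a polynomial factor only. We also
bound the time needed to construct descendants in the sense of Eick and Horn,
and we show that the groups of order at most $N$ can be listed in
$(\log N)^{O(1)}$ steps per group on average.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\gnu(n)$ be the number of isomorphism types of groups of order $n$. A
group construction algorithm has to produce one group of each type, and so it
needs at least $\gnu(n)$ steps. This paper investigates how close to that bound
one can get. An account of the construction problem and its history can be
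found in \cite{BEO02}.

The main practical tools are $p$-group generation \cite{OBr90}, the methods of
Besche and Eick \cite{BE99}, and the algorithm of Eick and Horn \cite{EH14} for
solvable groups. Eick and Horn prove that the descendants of a group correspond
to the orbits of a group of automorphisms on the allowable subgroups of a
covering group, and they construct the solvable groups by computing such
orbits. Covering groups for arbitrary finite groups are studied in \cite{DH21},
and there are fast methods for special orders and classes \cite{DEP22,DL21}.
The general methods come with no polynomial bound on the time per group, and the
orbits involved can be very long. For example, the elementary abelian group of
order $2^d$ has $O(d)$ descendants of order $2^{d+1}$, and these arise from
$2^{d(d+1)/2}-1$ allowable subgroups.

Recently, Barrera Acevedo, Dietrich and Horn \cite{BDH26} introduced canonical
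presentations for finite solvable groups, and Qiao and Zhang \cite{QZ26} showed
that isomorphism of groups of order $n$ can be tested in time $n^{O(1)}$. This
does not settle the construction problem. One still has to avoid generating
too many candidates, and comparing the groups in pairs takes time quadratic in
$\gnu(n)$. We use neither of these two results.

Our main result is Theorem \ref{main}: \emph{there is a deterministic algorithm
which, for every $n$, lists the groups of order $n$ up to isomorphism with
delay $n^{O(1)}$.} In particular its total running time is
\[ \gnu(n)\cdot n^{O(1)}. \]
Solvability is not assumed. Since the output consists of $\gnu(n)$
multiplication tables, the bound is optimal up to the value of the exponent. We
know of no earlier algorithm with polynomial delay, even for $2$-groups.

The idea is to split all the orbit problems which occur into irreducible pieces.
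If $p^a$ is the $p$-part of $n$, then only $p^{O(a^{8/3})}$ different pieces in
characteristic $p$ can arise. We solve each of them once, by brute force, and
store the answer. By Higman's bound, the groups found before that moment are
numerous enough to pay for this.

We give two further applications. The descendants of a finite group whose orders
divide $n$ can be constructed in polynomial time per descendant, apart from the
cost of these shared tables (Theorem \ref{desc}). And with the help of the
enumeration theorems of Li and Qiao \cite{LQ26} and Su and Xia \cite{SX26}, the
groups of order $p^a$ and the groups of order at most $N$ can be listed in time
\[ \gnu(p^a)\,(a\log p)^{O(1)}+p^{O(1)} \quad\text{and}\quad
   (\log N)^{O(1)}\sum_{m\le N}\gnu(m), \]
respectively (Theorem \ref{polylog}).

Our results depend on the classification of finite simple groups. They are
theoretical, and the algorithms have not been implemented. The algorithms store
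what they construct. We leave open whether polynomial delay is possible in
polynomial space, and whether Theorem \ref{polylog}(a) has an analogue for every
order.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The general approach of the algorithm}
\label{general}

We build groups one minimal normal subgroup at a time. In this section we fix
our conventions and show how the different ways of reaching the same group are
reconciled.

\subsection{Conventions and tools}

Throughout, $n\ge2$ is an integer and \emph{polynomial} means at most
$n^{O(1)}$. All implied constants are absolute. Algorithms are deterministic and
run on a random access machine with logarithmic cost. Dictionaries are stored as
tries, so that a key of polynomial length is looked up in polynomial time. The
\emph{delay} of a listing algorithm bounds the time before the first output,
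between consecutive outputs, and after the last output. Unless stated otherwise,
a group is given by its multiplication table, and a group of automorphisms by
generating permutations. We write $d(G)$ for the minimal number of generators of
$G$. The following standard facts are used freely.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item For a permutation group of polynomial degree, one can compute in
polynomial time normal closures and pointwise stabilizers. The same holds for
orbits, transporting elements, stabilizers, kernels and preimages in any given
action on a set of polynomial size \cite{Ser03}. Generating sets are always
reduced to size at most the square of the degree.
\item A composition series of a module over $\F_p$ can be found in time
polynomial in $p$ and the input length \cite{Ron90}. For $p,|Q|\le n+1$, the
regular module thus yields all irreducible $\F_pQ$-modules in polynomial time;
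there are at most $|Q|$ of them. Module homomorphisms, $Z^1$ and $H^2$ are
obtained from linear equations of polynomial size.
\item A non-abelian finite simple group $T$ has even order and is
$2$-generated, and $\Out(T)$ has a subnormal series of length at most $5$ with
cyclic factors \cite{AG84,GLS98}. The groups $T$ of order at most $n$ can be
written down in polynomial time from their standard generators. Isomorphisms and
automorphisms are found by trying all images of a generating pair.
\end{enumerate}

We also need Higman's bound \cite{Hig60}, valid for all primes $p$ and all
$a\ge0$:
\begin{equation}\label{higman}
\gnu(p^a)\ge p^{2a^2(a-6)/27}.
\end{equation}

Two of our subroutines consult tables, see Lemmas \ref{tables} and
\ref{maximal}. An entry is computed when it is first needed and is then kept.
The time for computing entries is called \emph{table time}. It is counted
separately: the polynomial time and delay bounds in Sections
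\ref{general}--\ref{nonabelian} exclude it.

\subsection{Ladders}

The following scheme is a version of Schmalz's ladder game \cite{Sch90}; compare
also McKay's generation by construction paths \cite{McK98}.

A \emph{ladder} is a class of objects, with isomorphisms between them, which has
the following structure. An object has a description of polynomial length and an
underlying set of polynomial size, and isomorphisms are bijections of underlying
sets. Each object has a \emph{level} in $\{0,\dots,2n+1\}$. The objects of least
level are isomorphic to a given \emph{root} with given automorphism group, and
such an isomorphism can be found in polynomial time. Every other object $X$ has
a non-empty set of \emph{marks}, and each marked object $(X,m)$ has a
\emph{parent}, which is an object of smaller level. Isomorphisms preserve
levels, carry marks to marks and induce isomorphisms of parents. Levels, sets of
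marks and parents can be computed in polynomial time.

Let $Y$ be an object, given with generators of $\Aut(Y)$, and let $\lambda$ be a
level. An \emph{extension routine} specifies a set $\cR(Y,\lambda)$ of
representatives for the isomorphism types of marked objects of level $\lambda$
with parent isomorphic to $Y$. It provides two algorithms.

\begin{enumerate}
\item \textbf{List.} Output the members $(X,m)$ of $\cR(Y,\lambda)$ with
polynomial delay, each with generators of $\Aut(X,m)$.
\item \textbf{Recognise.} Given $(X,m)$ of level $\lambda$ and an isomorphism
from its parent to $Y$, find in polynomial time a member $Z$ of
$\cR(Y,\lambda)$ and an isomorphism $(X,m)\to Z$.
\end{enumerate}

From an extension routine we build a \emph{library} of objects and a dictionary.
The keys of the dictionary are pairs $(Y,Z)$ with $Y$ in the library and
$Z\in\cR(Y,\lambda)$. The value at $(Y,Z)$ is a library object, together with an
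isomorphism onto it from the object underlying $Z$.

To \emph{locate} a marked object $(X,m)$ means to apply the algorithm
\alg{Identify} below to its parent, which gives a library object $Y$, and then to
apply \alg{Recognise}. The result is a key $(Y,Z)$ and an isomorphism
$(X,m)\to Z$.

\textbf{Algorithm} \alg{Identify}$(X)$
\begin{itemize}
\item If $X$ has least level, return the root and an isomorphism onto it.
\item Otherwise choose one mark $m$ and locate $(X,m)$.
\item Look up the key. Return the stored object and the composite isomorphism.
\end{itemize}

\textbf{Algorithm} \alg{Library}
\begin{itemize}
\item Put the root into the library.
\item For each further level $\lambda$ in increasing order, and each library
object $Y$ of smaller level, run through the $Z=(X,m)$ in $\cR(Y,\lambda)$.
Whenever $(Y,Z)$ is not yet in the dictionary, perform the next two steps.
\item For every mark $m'$ of $X$ locate $(X,m')$, obtaining a key $(Y',Z')$ and
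$\iota_{m'}:(X,m')\to Z'$. Store $(X,\iota_{m'}^{-1})$ at $(Y',Z')$.
\item Add $X$ to the library. As generators of $\Aut(X)$ take those of
$\Aut(X,m)$ and the $\iota_{m'}$ for which $(Y',Z')=(Y,Z)$.
\end{itemize}

\begin{theorem}\label{ladder}
For a ladder with an extension routine, \alg{Library} determines one object of
each isomorphism type, with its automorphism group. At every moment, the time
used so far is at most a polynomial times the current size of the library. On
completed levels \alg{Identify} is correct and takes polynomial time.
\end{theorem}

\begin{proof}
We use induction on the level. If the levels below $\lambda$ are correct, then
two marked objects of level $\lambda$ have the same key if and only if they are
isomorphic.

Completeness: The key of any marked object of level $\lambda$ is visited by the
loop, and it is in the dictionary afterwards. So \alg{Identify} maps every object
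of level $\lambda$ isomorphically onto a library object.

Non-redundancy: Suppose that $X$ is added for the key $(Y,(X,m))$ and is
isomorphic to an earlier library object $X_1$. Then $(X,m)\cong(X_1,m')$ for some
mark $m'$. Hence the key was entered when $X_1$ was added, a contradiction.

Automorphisms: A mark $m'$ lies in the $\Aut(X)$-orbit of $m$ exactly when its
key is $(Y,Z)$. In that case $\iota_{m'}$ is an automorphism of $X$ which takes
$m'$ to $m$. These elements and the stabilizer $\Aut(X,m)$ generate $\Aut(X)$.

Running time: \alg{Identify} makes a single recursive call, on a smaller level,
and so takes polynomial time. Thus adding an object takes polynomial time and
creates polynomially many keys. The outputs of \alg{List} give distinct keys,
and all but the current one are in the dictionary. Finally, \alg{List} is started
at most $2n+1$ times for each library object.
\end{proof}

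%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Orbits on small affine spaces}
\label{orbitsec}

In this section we describe our replacement for the orbit-stabilizer
calculation. Let $c_0\ge1$ be an absolute constant, to be fixed after Lemma
\ref{dimension}. Let $p$ be a prime and $a\ge1$ with $p^a\le n$. A
\emph{$(p,a)$-action} consists of a permutation group $A$ of polynomial degree,
an affine action of $A$ on an $\F_p$-space $V$, and a homomorphism
$\rho:A\to\GL(a,p)$, such that
\[ \dim V\le c_0a^{5/2} \quad\text{and}\quad
   \ker\rho \text{ induces a $p$-group on } V. \]
We require that $\rho(x)$ and the affine map induced by $x$ can be computed in
polynomial time for each $x\in A$. Neither $|A|$ nor $|V|$ need be polynomial.

\subsection{Completely reducible groups}

We use two bounds for finite linear groups of degree $e$ over $\F_p$. Primitive
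linear groups are understood to be irreducible.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item A completely reducible group can be generated by at most $3e/2$ elements
(Kov\'acs and Robinson \cite{KR91}).
\item A subnormal subgroup of a primitive group can be generated by
$O(\log 2e)$ elements (Holt and Roney-Dougal \cite{HRD13}).
\end{enumerate}
From (G1) alone one gets $p^{O(a^3)}$ completely reducible subgroups of
$\GL(a,p)$. To compete with \eqref{higman} we need an exponent $o(a^3)$.

\begin{lemma}\label{count}
The group $\GL(a,p)$ has at most $p^{O(a^{8/3})}$ completely reducible subgroups.
\end{lemma}

\begin{proof}
Let $L$ be such a subgroup. Every irreducible module is induced from a primitive
module of a subgroup. So $\F_p^a$ is a direct sum of \emph{blocks} which are
permuted by $L$, and the stabilizer of each block induces a primitive group on
it. There are at most $2^ap^{a^2}$ direct decompositions, and we fix one. Call a
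block small if its dimension is at most $\sqrt a$, and large otherwise. Let $L_1$
and $L_2$ be the groups induced by $L$ on the sum of the small blocks and on the
sum of the large blocks.

The group of all linear maps which permute the small blocks has order at most
$a!\,p^{a^{3/2}}=p^{O(a^{3/2})}$. It contains the completely reducible group
$L_1$. By (G1) there are $p^{O(a^{5/2})}$ possibilities for $L_1$.

There are $t\le\sqrt a$ large blocks. Let $N\unlhd L_2$, let $N_0$ be the kernel
of $N$ on the set of large blocks, and let $N_i$ be the subgroup of $N_0$ which
is trivial on the first $i$ of them. Then $N_{i-1}/N_i$ is the group induced by
$N_{i-1}$ on block $i$. Since $N_{i-1}\unlhd N_0\unlhd L_2$, it is subnormal in a
primitive group. By (G2),
\[ d(N)\le\log_2t!+t\cdot O(\log2a)=O(\sqrt a\log 2a). \]
Hence there are $p^{O(a^{5/2}\log2a)}$ possibilities for $L_2$ together with its
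normal subgroup $N=\{x\mid(1,x)\in L\}$. Finally, the subdirect product
$L\le L_1\times L_2$ is determined by an epimorphism $L_1\to L_2/N$. If one
exists, then $|L_2/N|\le|L_1|$, so there are at most
$|L_1|^{3a/2}=p^{O(a^{5/2})}$ of them.
\end{proof}

\subsection{The tables}

An \emph{irreducible instance} is an affine action of a completely reducible
group $L\le\GL(a,p)$ whose linear part is an irreducible $\F_pL$-module $W$ of
dimension at most $c_0a^{5/2}$. We encode it in two steps.

First, we choose generators which depend on $L$ alone. Order the vectors
$u_1,u_2,\dots$ of $\F_p^a$ lexicographically, and order the elements of $L$ by
their sequences of images. For every $i$ and every vector $u$, take the least
element of $L$ which fixes $u_1,\dots,u_{i-1}$ and maps $u_i$ to $u$, if there is
one. These elements generate $L$ and are found in polynomial time by (T1).

Second, we choose an origin and a non-zero $w\in W$, and form the standard basis
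of Parker \cite{Par84}. That is, starting from $w$, we apply the generators in a
fixed order to the vectors found so far, and keep each image which is
independent of them. The matrices of the generators on $W$ in this basis depend
only on $L$ and the isomorphism type of the pair $(W,w)$.

The \emph{code} of the instance is the list of generators together with their
affine maps in these coordinates. The \emph{table entry} of a code contains a
list of orbit representatives and generators for their stabilizers in $L$. For
every point it also contains an element of $L$ taking that point to its
representative. The entry is computed from the code alone, by brute force.

\begin{lemma}\label{tables}
For given $p$ and $a$, the entries of all possible codes together take time
$p^{O(a^{8/3})}$ to compute.
\end{lemma}

\begin{proof}
One entry takes time $(p^a|L||W|)^{O(1)}=p^{O(a^{5/2})}$, so it suffices to count
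codes. Lemma \ref{count} bounds the choices for $L$. There are then at most $|L|$
choices for $W$ and $|W|$ choices for $w$. The translation parts of the action
form a cocycle in $Z^1(L,W)$.

Let $D$ be the kernel of $L$ on $W$. Aschbacher and Guralnick \cite{AG84} proved
that $|H^1(L/D,W)|<|W|$ for a faithful irreducible module $W$. The quotient of
$D$ by the common kernel of all $L$-homomorphisms $D\to W$ is isomorphic to $W^j$
for some $j$, whence $|\Hom_L(D,W)|=|\End_L(W)|^j\le|W|^j\le|D|$. The
inflation-restriction sequence gives $|Z^1(L,W)|\le|W|^2|L|$. So each $L$ has
only $p^{O(a^{5/2})}$ codes.
\end{proof}

\subsection{The orbit algorithm}

We reduce to irreducible instances by descending along submodules. This is a
standard device for solvable matrix groups, see \cite{Luk92,HEO05}, and
reductions of this kind also occur in \cite{QZ26}.

\begin{theorem}\label{orbits}
Every $(p,a)$-action has a set of orbit representatives with the following
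properties.
\begin{enumerate}
\item The representatives can be listed with polynomial delay, each with
generators of its stabilizer in $A$.
\item Given $v\in V$, an element of $A$ taking $v$ to its representative can be
found in polynomial time.
\end{enumerate}
Only the table for $(p,a)$ is used, and \textup{(b)} consults only entries which
\textup{(a)} consults.
\end{theorem}

\begin{proof}
We define a tree. Its nodes are pairs $(B,Y)$, where $B\le A$ leaves the affine
subspace $Y\subseteq V$ invariant, and its root is $(A,V)$. If $Y$ is a point, the
node is a leaf. Otherwise let $U$ be the $B$-module of differences of points of
$Y$, compute a maximal submodule $U'$, and put $W=U/U'$. Let $\ol Y$ be the set of
cosets of $U'$ in $Y$, which is an affine space over $W$. The children of $(B,Y)$
are the pairs $(\Stab_B(Y'),Y')$, where $Y'$ runs through representatives of the
$B$-orbits on $\ol Y$.

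An element of $B$ which maps one point of $Y'$ to another stabilizes $Y'$. By
induction on $\dim Y$, the leaves below $(B,Y)$ therefore represent the
$B$-orbits on $Y$, and each comes with its stabilizer in $B$.

We have to solve the orbit problem on $\ol Y$. Compute a composition series of
$\F_p^a$ under $\rho(B)$, and let $\sigma:B\to\GL(a,p)$ be the action on the direct
sum of its factors. Then $L=\sigma(B)$ is completely reducible. Put
$K=\ker\sigma$. Since $\rho(K)$ is unipotent, $K$ induces a $p$-group on $V$. Its
fixed space in $W$ is thus a non-zero $B$-submodule, and so is all of $W$. Hence
$K$ acts on $\ol Y$ by translations, through a homomorphism $\tau:K\to W$. The
image of $\tau$ is a $B$-submodule, which leaves two cases.

\textbf{Case 1:} $\tau(K)=0$. The action on $\ol Y$ factors through $L$ and is an
irreducible instance. We compute its code and read representatives,
transporting elements and stabilizers from the table, one at a time. We pull them
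back along $\sigma$ by (T1), regarding $L$ as a permutation group on $p^a\le n$
vectors.

\textbf{Case 2:} $\tau(K)=W$. There is one orbit; let $Y'$ be a point of $\ol Y$.
Among the generators of $K$ choose $k_1,\dots,k_r$ whose images form a basis of
$W$. Linear algebra gives a product $k_1^{e_1}\cdots k_r^{e_r}$ taking any given
point to $Y'$. In particular we can \emph{correct} any element of $B$ by such a
product so that it fixes $Y'$. Now $\ker\tau$ is the normal closure in $K$ of the
commutators, the $p$-th powers and the corrections of the generators of $K$.
Further, $\ker\tau$ and the corrected generators of $B$ generate a subgroup of
$\Stab_B(Y')$ which supplements $K$ and contains $K\cap\Stab_B(Y')$. This subgroup
is the whole stabilizer.

In both cases we can pass in polynomial time to the next child, and we can move a
given point of $Y$ into a child. The tree has depth at most $\dim V$, and every
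node with $\dim Y>0$ has a child. Depth-first search gives (a), and following one
path gives (b). The data at a node depend only on the input and the path to that
node, so both procedures use the same tree.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Abelian minimal normal subgroups}
\label{abelian}

Let $Q$ be a finite group and $S$ an irreducible $\F_pQ$-module with
$|Q||S|\le n$. Let $p^a$ be the $p$-part of $|Q||S|$. We show that Theorem
\ref{orbits} applies to $H^2(Q,S)$.

\begin{lemma}\label{dimension}
We have $\dim H^2(Q,S)=O(a^2\log2a)$.
\end{lemma}

\begin{proof}
Let $S$ be induced from a primitive module $S_0$ of $R\le Q$, and let $K$ be the
kernel of $R$ on $S_0$. By Shapiro's lemma and the Lyndon--Hochschild--Serre
spectral sequence, $\dim H^2(Q,S)$ is at most
\[ \dim H^2(R/K,S_0)+\dim H^1(R/K,\Hom(K,S_0))+\dim H^2(K,S_0)^R. \]
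As $S_0$ is faithful and irreducible for $R/K$, the first term is at most
$18.5\dim S_0\le18.5a$ by \cite[Theorem C]{GKKL07}. The second is at most
$d(R/K)\dim\Hom(K,S_0)$, which is $O(a^2\log2a)$ by (G2).

The third space is $\Hom_R(H_2(K,\F_p),S_0)$. Since $S_0$ is irreducible, its
dimension is at most $\dim H_2(K,\F_p)=\dim H^2(K,\F_p)$. This does not decrease
when $K$ is replaced by a Sylow $p$-subgroup. Such a subgroup has a
power-commutator presentation with at most $a(a+1)/2$ relations, and that number
bounds the third term.
\end{proof}

We fix $c_0\ge1$ so that the bound in Lemma \ref{dimension} is at most
$c_0a^{5/2}$. Let $C$ be the group of \emph{compatible pairs}, that is, of all
$(\alpha,\beta)\in\Aut(Q)\times\GL(S)$ with $\beta(qs)=\alpha(q)\beta(s)$ for
$q\in Q$ and $s\in S$. It is a permutation group on the disjoint union of $Q$ and
$S$, and it acts on $H^2(Q,S)$. The pairs induced by elements of $Q$ form a normal
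subgroup $I$, which acts trivially on $H^2(Q,S)$. Let $P$ be a Sylow $p$-subgroup
of $Q$ and let $C_P$ be its stabilizer in $C$.

\begin{lemma}\label{isaction}
We have $C=IC_P$. Let $\rho$ be the action of $C_P$ on $P/\Phi(P)\oplus S$, padded
to degree $a$ with a trivial summand. Then $C_P$, $H^2(Q,S)$ and $\rho$ form a
$(p,a)$-action.
\end{lemma}

\begin{proof}
The first claim is Sylow's theorem. The automorphisms of $P$ which are trivial on
$P/\Phi(P)$ form a $p$-group, so $\ker\rho$ induces a $p$-group on $H^2(P,S)$. The
restriction $H^2(Q,S)\to H^2(P,S)$ is injective and $C_P$-equivariant. Lemma
\ref{dimension} bounds the dimension.
\end{proof}

\begin{theorem}\label{abroutine}
Let $Q$ and $\Aut(Q)$ be given, and let $m\le n$ be such that $m/|Q|>1$ is a power
of $p$. There are algorithms \alg{List} and \alg{Recognise} for the pairs $(G,M)$
in which $|G|=m$ and $M$ is a minimal normal subgroup with $G/M\cong Q$. They use
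the table for $(p,a)$, where $p^a$ is the $p$-part of $m$.
\end{theorem}

\begin{proof}
The group $\Aut(Q)$ permutes the isomorphism types of irreducible modules of order
$m/|Q|$, and a pair $(G,M)$ determines one orbit. There are at most $|Q|$ types,
so we can compute orbit representatives $S$ and their stabilizers. The group $C$
for $S$ is generated by the pairs $(1,\beta)$ with $0\ne\beta\in\End_Q(S)$, together
with one pair $(\alpha,\beta)$ for each generator $\alpha$ of the stabilizer. Since
$P$ has at most $|Q|$ conjugates, we obtain $C_P$ by (T1).

Write $G_\delta$ for the extension of $S$ by $Q$ with cocycle $\delta$. A pair in
$C$ is induced by an isomorphism $(G_\delta,S)\to(G_\epsilon,S)$ if and only if it
maps $[\delta]$ to $[\epsilon]$, and every such isomorphism induces a pair in $C$;
see \cite{Rob81}. Lifting a pair amounts to writing a given cocycle as a
coboundary, which is a linear problem. The lifts of $(1,1)$ to $G_\delta$ form a
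group isomorphic to $Z^1(Q,S)$.

For \alg{List}, apply Theorem \ref{orbits}(a) to $C_P$ for each $S$. By Lemma
\ref{isaction} this yields representatives of the $C$-orbits. For each
representative compute a cocycle $\delta$ by a fixed rule, and output
$(G_\delta,S)$. Its automorphism group is generated by $Z^1(Q,S)$, the inner
automorphisms, and lifts of the generators of $\Stab_{C_P}([\delta])$.

For \alg{Recognise}, alter the given isomorphism $G/M\to Q$ by an automorphism of
$Q$ so that $M$ becomes isomorphic to a representative $S$. Read off a cocycle,
apply Theorem \ref{orbits}(b), and lift the resulting pair.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-abelian minimal normal subgroups}
\label{nonabelian}

Let $M$ be a non-abelian minimal normal subgroup of $G$ and let $T$ be one of its
simple direct factors. Put $Q=G/M$ and $H=N_G(T)/M$, and let
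$\theta:H\to\Out(T)$ be induced by conjugation. We call $(Q,H,T,\theta)$ the
\emph{data} of $(G,T)$. Then $M\cong T^k$ with $k=|Q:H|\le\log_2|G|$. We discuss
first the subgroup $H$ and then the extension.

\subsection{Subgroups of small index}

A group can have more than polynomially many subgroups of logarithmic index.
We shall therefore reach $H$ through a chain of maximal subgroups.

\begin{lemma}\label{maximal}
Let $|H|\le n$ and $2\le k\le\log_2n$. The maximal subgroups of index $k$ in $H$
can be determined in polynomial time. The method uses a table which depends only
on $k$ and takes time $2^{O(k^{8/3})}$ to compute.
\end{lemma}

\begin{proof}
A generating tuple of a group numbers its elements: order them by their least
words, comparing words by length and then lexicographically. Run through all
tuples of at most $\log_2k!$ elements of $\Sym(k)$ which generate a primitive
group. Under the numbered multiplication table of that group store its point
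stabilizers, without repetition. This takes time $2^{O(k^2\log^2k)}$.

Let $X$ be a group with $|X|\le\min(n,k!)$. Choose a generating tuple of length at
most $\log_2|X|$ and look up the numbered multiplication table. Every faithful
primitive action of $X$ of degree $k$ takes our tuple to one of those considered.
Hence we find exactly the core-free maximal subgroups of index $k$ in $X$. There
are polynomially many, since $X$ has $O(|X|^{3/2})$ maximal subgroups by Liebeck,
Pyber and Shalev \cite{LPS07}.

It remains to find polynomially many candidates for the core $N$ of a maximal
subgroup of $H$. Choose a prime $r\le n+1$ not dividing $|H|$. The permutation
module over $\F_r$ on the cosets of the maximal subgroup has a non-trivial
irreducible summand. Its kernel is $N$, because a larger normal subgroup is
transitive and fixes only the constant vectors. So it suffices to apply the
previous paragraph to $X=H/N$, where $N$ runs through those kernels of irreducible
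$\F_rH$-modules which have index at most $k!$.
\end{proof}

\subsection{The extensions}

The next lemma is classical extension theory for a kernel with trivial centre. We
include the proof because we need the maps explicitly. We write $c_g$ for the map
$x\mapsto gxg^{-1}$ on the minimal normal subgroup in question.

\begin{lemma}\label{data}
\begin{enumerate}
\item Let $H\le Q$, let $T$ be non-abelian simple and let
$\theta\in\Hom(H,\Out(T))$. A pair $(G,T)$ with these data can be constructed in
time $|G|^{O(1)}$.
\item Let $(G,T)$ and $(G',T')$ have data $(Q,H,T,\theta)$ and
$(Q',H',T',\theta')$. Isomorphisms $\alpha:(Q,H)\to(Q',H')$ and $\beta:T\to T'$ are
induced by an isomorphism $(G,T)\to(G',T')$ if and only if
$\theta'(\alpha(h))=\beta\theta(h)\beta^{-1}$ for all $h\in H$. Such an isomorphism
can be found in time $|G|^{O(1)}$, and any two differ by conjugation with an
element of $M$.
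\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $q_1=1,q_2,\dots,q_k$ be a left transversal of $H$ in $Q$. For $q\in Q$
write $qq_i=q_{j(i)}h_i$ with $h_i\in H$. Let $q$ send the factor $i$ of $T^k$ to the
factor $j(i)$ via $\theta(h_i)$. This defines a homomorphism
$Q\to\Out(T)\wr\Sym(k)=\Out(T^k)$. Take for $G$ the group of pairs in
$Q\times\Aut(T^k)$ whose components have the same image in $\Out(T^k)$, and for $T$
the first factor of $\Inn(T^k)$.

(b) The condition is clearly necessary. Suppose that it holds. Choose a left
transversal $g_1=1,g_2,\dots,g_k$ of $N_G(T)$, and elements $g_i'\in\alpha(g_iM)$
with $g_1'=1$. Define $\mu:M\to M'$ by
$\mu(g_itg_i^{-1})=g_i'\beta(t)g_i'^{-1}$ for $t\in T$.

Let $g\in G$ and $g'\in\alpha(gM)$. If $gg_i=g_jh$ with $h\in N_G(T)$, then
$g'g_i'=g_j'h'$ with $h'\in\alpha(hM)$. The condition now shows, factor by factor,
that $\mu c_g\mu^{-1}$ and $c_{g'}$ differ by an inner automorphism of $M'$. As
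$Z(M')=1$, exactly one $g'\in\alpha(gM)$ satisfies $c_{g'}=\mu c_g\mu^{-1}$. By this
uniqueness, $g\mapsto g'$ is a homomorphism. It extends $\mu$ and induces $\alpha$,
so it is the required isomorphism.

An automorphism of $G$ which is trivial on $Q$ and on $T$ induces an inner
automorphism on each $g_iTg_i^{-1}$. After composing with conjugation by an element
of $M$, it is trivial on both $M$ and $Q$. It is then the identity, since
$Z(M)=1$.
\end{proof}

\begin{theorem}\label{nonabroutine}
Let $H\le Q$, the group $\Aut(Q,H)$ and $m\le n$ be given. There are algorithms
\alg{List} and \alg{Recognise} for the pairs $(G,T)$ with $|G|=m$ and
$(G/M,N_G(T)/M)\cong(Q,H)$. They use no tables.
\end{theorem}

\begin{proof}
By (T3) we can run through the simple groups $T$ with $|Q||T|^{|Q:H|}=m$. We claim
that $\Hom(H,\Out(T))$ can be listed in polynomial time. Pulling back the series
in (T3) along a homomorphism $\theta$ gives a chain
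$H=H_0\unrhd\dots\unrhd H_5=\ker\theta$ with cyclic factors. Each $H_{i+1}$ is the
kernel of one of the at most $|H_i|$ homomorphisms $H_i\to\Z/|H_i|\Z$, so there are
at most $n^5$ such chains. For each chain with $H_5\unlhd H$, the quotient $H/H_5$
is generated by five known elements, and we try all their images. This proves the
claim.

By Lemma \ref{data}, the isomorphism types in question correspond to the orbits
of $\Aut(Q,H)\times\Aut(T)$ on $\Hom(H,\Out(T))$. Orbits, transporting elements and
stabilizers are found by (T1) and lifted by Lemma \ref{data}(b). The group
$\Aut(G,T)$ is generated by the lifts of the stabilizer and the conjugations by
elements of $M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The groups of a given order}
\label{order}

We now assemble one ladder which contains all groups of order dividing $n$. Its
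root is the trivial group, and it has two kinds of objects.

\begin{itemize}
\item \emph{Groups} $G$ of order dividing $n$, also written $(G,G)$. The level is
$2|G|$. A mark is either an abelian minimal normal subgroup $M$, with parent $G/M$,
or a simple factor $T$ of a non-abelian minimal normal subgroup $M$, with parent
$(G/M,N_G(T)/M)$.
\item \emph{Proper pairs} $(Q,H)$ with $H<Q$, whose \emph{weight}
$w=|Q|\,2^{|Q:H|}$ divides $n$. The level is $2w+1$. A mark is a subgroup $H'\le Q$
in which $H$ is maximal, with parent $(Q,H')$.
\end{itemize}

\begin{lemma}\label{mainladder}
This is a ladder, and it has an extension routine.
\end{lemma}

\begin{proof}
Parents are objects of smaller level. For a mark $T$ this holds because $|T|$ is
even and larger than $2$, so that $|Q|2^k$ is a proper divisor of $|Q||T|^k$; the
other cases are clear. Minimal normal subgroups are normal closures of single
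elements, and the marks of $(Q,H)$ have the form $\langle H,q\rangle$. So marks can
be found in polynomial time.

Let $Y=(Q,H)$ with $H\le Q$. For an even level $2m$ with $m$ dividing $n$, use
Theorem \ref{nonabroutine} and, if $H=Q$ and $m/|Q|$ is a prime power, also
Theorem \ref{abroutine}. For an odd level, the marked objects with parent $Y$
correspond to the $\Aut(Y)$-orbits on the maximal subgroups of $H$ of a prescribed
index. These are handled by Lemma \ref{maximal} and (T1).
\end{proof}

The next lemma shows that the tables are paid for by groups which have already
been found.

\begin{lemma}\label{incremental}
Run \alg{Library} on this ladder. At any moment when the library contains $g$
groups, the time used so far, including table time, is at most $g\cdot n^{O(1)}$.
\end{lemma}

\begin{proof}
Let $(Q,H)$ be a proper pair of weight $w$ in the library. The wreath product
$X=C_2\wr Q$, formed with the action on the cosets of $H$, has order $w$. Its level
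is smaller, so it is in the library up to isomorphism. Let $x\in X$ generate the
coordinate belonging to $H$. Its normal closure is the base group $B$, and
$(X/B,C_X(x)/B)\cong(Q,H)$. Thus the library contains at most $ng$ proper pairs. By
Theorem \ref{ladder}, the time other than table time is at most $g\cdot n^{O(1)}$.

Regard the table of Lemma \ref{maximal} for the index $k$ as part of the table for
$(2,k)$. Work on the levels $2m$ and $2m+1$, including the recursive calls of
\alg{Identify}, uses only tables for pairs $(p,a)$ with $p^a$ dividing $m$. So once
the table for $(p,a)$ has been touched, the library contains all groups of order
$p^{a-1}$. By Lemmas \ref{tables} and \ref{maximal} and by \eqref{higman}, the time
spent on this table is at most
\[ p^{ca^{8/3}}\le p^{c'}\,p^{2(a-1)^2(a-7)/27}\le n^{c'}\gnu(p^{a-1})\le n^{c'}g \]
for absolute constants $c$ and $c'$. There are at most $\log_2n$ pairs $(p,a)$.
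\end{proof}

The library reaches the order $n$ only at the end, while we need output from the
start. Let $E(m)$ be the direct product of elementary abelian groups which has
order $m$, and call a group \emph{reduced} if it has no direct factor of prime
order. Equivalently, for each prime $p$, every central element of order $p$ lies in
$G'G^p$; so this can be tested in polynomial time. By the Krull--Schmidt theorem,
every finite group is isomorphic to $G_0\times E(m)$ for a reduced group $G_0$,
which is unique up to isomorphism.

In the following algorithm $c$ is a sufficiently large absolute constant. The idea
of using cheap outputs to bridge long computations is used by Goldberg \cite{Gol92}
for listing graphs.

\textbf{Algorithm} \alg{AllGroups}$(n)$
\begin{itemize}
\item Run \alg{Library} on the above ladder. Whenever a reduced group $G_0$ enters
the library, append $G_0\times E(n/|G_0|)$ to a queue.
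\item For $i=1,2,\dots$, interrupt this computation after $(i+1)n^c$ steps, remove
the first group from the queue and output it.
\item When the computation has finished, output the rest of the queue.
\end{itemize}

\begin{theorem}\label{main}
\begin{enumerate}
\item \alg{AllGroups} outputs exactly one multiplication table for each
isomorphism type of groups of order $n$. Counting all table time, its delay is
$n^{O(1)}$ and its running time is $\gnu(n)\cdot n^{O(1)}$.
\item It leaves a library of the groups of order dividing $n$, with their
automorphism groups. Any such group can then be mapped isomorphically onto its
library representative in time $n^{O(1)}$.
\item The same holds for the classes of solvable, supersolvable and nilpotent
groups, with $\gnu(n)$ replaced by the number of groups of order $n$ in the class.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Completeness and non-redundancy: The map $G_0\mapsto G_0\times E(n/|G_0|)$ is a
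bijection from the types of reduced groups of order dividing $n$ to the types of
groups of order $n$. By Theorem \ref{ladder}, each of the former enters the library
exactly once.

Delay: If $G_0\times E(m)$ is in the library, then so is $G_0$, as the levels are
treated in increasing order. Hence at every moment at least a fraction $1/n$ of the
groups in the library are reduced. By Lemma \ref{incremental} we can choose $c$ so
that $t\le n^c(r+1)$ whenever the computation has made $t$ steps and has appended
$r$ groups to the queue. At step $(i+1)n^c$ we thus have $r\ge i$, so a group is
available for the $i$-th output. The same inequality shows that the computation
ends within $(\gnu(n)+1)n^c$ steps.

(b) This follows from Theorem \ref{ladder}. No further table time arises, because
\alg{Recognise} consults only entries which \alg{List} has already created.

(c) Omit the proper pairs and the non-abelian marks. For supersolvable groups admit
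only modules $S$ of dimension $1$ in Theorem \ref{abroutine}, and for nilpotent
groups only trivial modules. This gives a ladder whose objects are the groups of
the class with order dividing $n$. Each class contains all $p$-groups and is closed
under quotients and direct products, so the proofs above apply unchanged.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Descendants}
\label{descsec}

In this section we bound the complexity of the problem solved by Algorithm II of
\cite{EH14}. We recall the definitions from there. Let $\nu_0(G)=F(G)$ be the
Fitting subgroup, and let $\nu_{i+1}(G)=[F(G),\nu_i(G)]\,\nu_i(G)^e$, where $e$ is
the product of the primes dividing $|F(G)|$. The \emph{$F$-class} of $G$ is the
least $c$ with $\nu_c(G)=1$. If $G$ has $F$-class $c\ge1$, then a \emph{descendant}
of $G$ is a group $H$ of $F$-class $c+1$ with $H/\nu_c(H)\cong G$.

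For nilpotent groups the $\nu_i$ commute with epimorphisms. In general
$\nu_1(H)\le\Phi(H)$. So for a normal subgroup $M\le\nu_1(H)$, Gasch\"utz's theorem
gives $F(H/M)=F(H)/M$, and hence $\nu_i(H/M)=\nu_i(H)M/M$ for all $i$.

\begin{theorem}\label{desc}
Let $G$ be a finite group of $F$-class $c\ge1$, given with $\Aut(G)$. Let $n$ be a
multiple of $|G|$, and let $D$ be the number of isomorphism types of descendants of
$G$ with order dividing $n$. These descendants and their automorphism groups can be
determined in time $(D+1)\,n^{O(1)}$ plus table time. The table time, for all groups
$G$ together, is at most $\sum p^{O(a^{8/3})}$, summed over the prime powers $p^a$
dividing $n$.
\end{theorem}

\begin{proof}
We define a ladder with root $G$. Its objects are the groups $H$ of order dividing
$n$ with $\nu_{c+1}(H)=1$ and $H/\nu_c(H)\cong G$. The description of $H$ includes an
epimorphism onto $G$ with kernel $\nu_c(H)$, which isomorphisms need not respect.
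The level is $|H|$. The marks are the minimal normal subgroups $M\le\nu_c(H)$, and
the parent is $H/M$. By Theorem \ref{ladder} and Lemma \ref{tables} it suffices to
give an extension routine.

Let $Q$ be an object. We follow the proof of Theorem \ref{abroutine}, and need
only the modules $S$ on which $F(Q)$ acts trivially. For $v\in H^2(Q,S)$ let $Q_v$
be the corresponding extension; then $F(Q_v)$ is the preimage of $F(Q)$. For
$i\ge1$ put
\[ V_i=\{v\in H^2(Q,S)\mid S\cap\nu_i(Q_v)=1\}. \]
This set contains $0$ and is invariant under compatible pairs. Since $S$ is
irreducible and $\nu_{c+1}(Q_v)\le S$, the pair $(Q_v,S)$ is a marked object if and
only if $v\in V_{c+1}\setminus V_c$.

To compute $V_i$ we use an analogue of the covering group and nucleus of
\cite{EH14}. Let $v_1,\dots,v_r$ be a basis of $H^2(Q,S)$, where we may assume
$r\ge1$, and let $Q^*$ be the fibre product of the $Q_{v_j}$ over $Q$. This is an
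extension of $S^r$ by $Q$, and $F(Q^*)$ is the preimage of $F(Q)$. It is a
permutation group of degree $r|Q||S|$, so $N_i=S^r\cap\nu_i(Q^*)$ can be computed by
(T1). For $v=\sum x_jv_j\ne0$, the group $Q_v$ is the quotient of $Q^*$ by the kernel
of
\[ \xi_v:S^r\to S,\qquad (s_1,\dots,s_r)\mapsto\textstyle\sum x_js_j. \]
Dedekind's law gives $S\cap\nu_i(Q_v)=\xi_v(N_i)$. Hence $V_i$ is the subspace
defined by the linear conditions $\xi_v(N_i)=0$.

Now apply Theorem \ref{orbits} to $C_P$ acting on $V_{c+1}/V_c$, and discard the
zero orbit. For each remaining representative apply it again, to the stabilizer
acting affinely on that coset of $V_c$. This lists and recognises the orbits on
$V_{c+1}\setminus V_c$, with their stabilizers. The rest of the routine is as in
Theorem \ref{abroutine}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The groups of prime-power order}

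A group of order $p^a$ has a power-commutator presentation of length
$(a\log p)^{O(1)}$. We show that, on average, this much time also suffices to
construct it. The reason is that almost all of these groups come in large families
which share one commutator map, and a family can be listed without any orbit
computation.

A $p$-group has $F$-class at most $2$ if and only if its Frattini subgroup is
central and elementary abelian. We recall Higman's description of these groups
\cite{Hig60}, in the form given in \cite[Section 2]{SX26}. For $d,k\ge1$ let
\[ \Gamma=\GL(d,p)\times\GL(k,p),\qquad \cB=\Hom(\Lambda^2\F_p^d,\F_p^k). \]
A \emph{power map} for $\beta\in\cB$ is a map $\pi:\F_p^d\to\F_p^k$ which is linear if
$p$ is odd, and satisfies $\pi(u+v)=\pi(u)+\pi(v)+\beta(u,v)$ if $p=2$. The power maps
for $\beta$ form an affine space of dimension $dk$. The groups $G$ of order $p^{d+k}$
and $F$-class $2$ with $d(G)=d$ correspond to the $\Gamma$-orbits of those pairs
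$(\beta,\pi)$ whose values span $\F_p^k$. The coordinates of $(\beta,\pi)$ are the
exponents of a power-commutator presentation.

Every stabilizer $\Gamma_\beta$ contains the group $\Gamma_0$ of scalar pairs
$(x,x^2)$, which has order $p-1$. We call $\beta$ \emph{rigid} if
$\Gamma_\beta=\Gamma_0$. We use the following results, in which $\varepsilon>0$ is an
absolute constant, $p$ is any prime and $a$ exceeds an absolute bound.

\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $\gnu(p^a)=p^{2a^3/27-4a^2/9+O(a)}$, and at most
$p^{-\varepsilon a^2}\gnu(p^a)$ groups of order $p^a$ have $F$-class at least $3$
\cite[Theorems 1.1 and 1.4]{LQ26}.
\item If $d+k=a$ and $|d/a-2/3|\le1/10$, then the average of $|\Gamma_\beta|$ over
$\beta\in\cB$ is at most $p-1+p^{-\varepsilon a^2}$ \cite[Proposition 3.1]{SX26}.
\item If $2^a\le N<2^{a+1}$, then
$\sum_{m\le N}\gnu(m)\le(1+2^{-\varepsilon a^2})\gnu(2^a)$ \cite[Theorem 1.1]{SX26}.
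\end{enumerate}

\begin{lemma}\label{commutator}
Let $d+k=a$ and $n=p^a$. Representatives $\beta$ of the $\Gamma$-orbits on $\cB$, with
generators of $\Gamma_\beta$, can be determined in polynomial time per orbit plus the
table time for $(p,a)$.
\end{lemma}

\begin{proof}
Let $V$ be the space of alternating forms on $\F_p^d$. Sending $\beta$ to the span $X$
of its $k$ coordinate forms identifies the $\Gamma$-orbits on $\cB$ with the
$\GL(d,p)$-orbits on the subspaces of $V$ of dimension at most $k$. These subspaces
form a ladder with underlying set $\F_p^d$ and root $0$. The level is the dimension,
the marks are the hyperplanes, and the parent is the mark itself.

The marked objects with parent $Y$ correspond to the orbits of
$\Aut(Y)\times\F_p^\times\le\GL(a,p)$ on the non-zero vectors of $V/Y$. Their
automorphism groups are the projections of the stabilizers to $\Aut(Y)$. So Theorem
\ref{orbits} provides an extension routine, and Theorem \ref{ladder} applies.

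Finally, $\Gamma_\beta$ maps onto $\Aut(X)$, and generators are lifted by linear
algebra. The kernel is the pointwise stabilizer in $\GL(k,p)$ of the image of $\beta$.
\end{proof}

\begin{theorem}\label{polylog}
\begin{enumerate}
\item The groups of order $p^a$ can be listed up to isomorphism, by
power-commutator presentations, in time $\gnu(p^a)\,(a\log p)^{O(1)}+p^{O(1)}$.
\item The groups of order at most $N$ can be listed up to isomorphism in time
$(\log N)^{O(1)}\sum_{m\le N}\gnu(m)$. Here those of order
$2^{\lfloor\log_2N\rfloor}$ are given by power-commutator presentations and the
others by multiplication tables.
\end{enumerate}
Both bounds include all table time.
\end{theorem}

\begin{proof}
(a) Put $n=p^a$. For bounded $a$, Theorem \ref{main} gives the time $p^{O(1)}$, so let
$a$ be large. Call a quantity \emph{negligible} if it is at most
$p^{-\eta a^2}\gnu(n)$ for some absolute $\eta>0$ and all large $a$. A polynomial
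times a negligible quantity is negligible. By (E1), the table time and the number of
groups of order properly dividing $n$ are negligible.

First construct the library for $p^{a-1}$. Each group of order $n$ and $F$-class at
least $3$ is a descendant of exactly one library group, and that group has $F$-class
at least $2$. Apply Theorem \ref{desc} to all library groups of $F$-class at least
$2$, and output presentations of the descendants of order $n$. By (E1) this takes
negligible time. Also output the elementary abelian group.

It remains to treat $F$-class $2$. For each decomposition $a=d+k$ we list the orbits
on $\cB$ by Lemma \ref{commutator}. For a representative $\beta$ we need the orbits of
$\Gamma_\beta\le\GL(a,p)$ on the power maps. The \emph{slow method} is to list them by
Theorem \ref{orbits} and to discard the pairs whose values do not span $\F_p^k$.

\textbf{Case 1:} $|d/a-2/3|>1/10$. We use the slow method for every $\beta$. The
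number of all pairs $(\beta,\pi)$ is $p^{kd(d+1)/2}$. On $[0,1]$ the function
$x^2(1-x)/2$ attains its maximum $2/27$ only at $x=2/3$. So by \eqref{higman} the
number of pairs is negligible, and hence so is the time.

\textbf{Case 2:} $|d/a-2/3|\le1/10$. We use the slow method only for non-rigid
$\beta$. Put $u=|\cB|\,p^{dk}/|\Gamma|$. This is at most the number of orbits on all
pairs. The orbits of pairs whose values span a space of dimension $j$ correspond to
distinct groups of order $p^{d+j}$, so $u\le2\gnu(n)$. By (E2), the number of orbits
on $\cB$ is
\[ \frac1{|\Gamma|}\sum_{\beta\in\cB}|\Gamma_\beta|\le u\,p^{1-dk}. \]
A non-rigid $\beta$ satisfies $|\Gamma_\beta|\le2(|\Gamma_\beta|-(p-1))$. Again by (E2),
the number of orbits of pairs with non-rigid $\beta$ is at most
\[ \frac{p^{dk}}{|\Gamma|}\sum_{\beta\text{ non-rigid}}|\Gamma_\beta|
   \le2u\,p^{-\varepsilon a^2}. \]
Both numbers are negligible. So Lemma \ref{commutator} and the slow method take
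negligible time.

Now let $\beta$ be rigid. Then $\beta$ is onto, since $k\ge2$ and otherwise a
transvection in $\GL(k,p)$ would fix it. If $p=2$, then $\Gamma_0$ is trivial and we
output all power maps. If $p$ is odd, then $(x,x^2)$ multiplies each power map by $x$.
We then output the zero map and the maps whose first non-zero coordinate is $1$. In
either case each presentation takes time $(a\log p)^{O(1)}$.

(b) Let $2^a\le N<2^{a+1}$. Use (a) for the order $2^a$ and Theorem \ref{main} for all
other orders. By (E3) the latter take time at most
$N^{O(1)}2^{-\varepsilon a^2}\gnu(2^a)=O(\gnu(2^a))$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
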